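# Allard's theorem at the critical exponent and Semmes's bi-Lipschitz problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Allard's regularity theorem at the scale-invariant exponent, in every dimension and codimension. An integral $m$-varifold with almost minimal mass ratio and mean curvature small in $L^m$ has a $(1+\varepsilon)$-bi-Lipschitz parametrization of class $W^{2,m}$. This was known for $m=2$. We also construct, for every $m\ge2$, chord-arc hypersurfaces with arbitrarily small constant that have no bi-Lipschitz parametrization. This answers a question of Semmes.

## 1. Introduction

Mondino [Mo] constructs integral $m$-varifolds minimizing $\int|H|^p$ and $\int|A|^p$ for $p>m$. His constants blow up as $p\downarrow m$, and the regularity theorems he uses or discusses, due to Allard [Al], Duggan [Du] and Hutchinson [Hu], also require $p>m$. For $p<m$ no such theorem holds, since tiny spheres have almost no energy. We treat the remaining exponent $p=m$, which is the Willmore case when $m=2$.

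Throughout, $2\le m<N$. We write $B(x,r)\subset\mathbb R^N$ and $D(x,r)\subset\mathbb R^m$ for open balls, and $B_r,D_r$ when $x=0$. Linear $m$-planes are identified with their orthogonal projections. For $x\in\Sigma\subset\mathbb R^N$ put
$$\beta(x,r,P)=\frac1r\max\Big\{\sup_{y\in\Sigma\cap B(x,r)}\operatorname{dist}(y,x+P),\ \sup_{y\in(x+P)\cap B(x,r)}\operatorname{dist}(y,\Sigma)\Big\},$$
and $\beta(x,r)=\min_P\beta(x,r,P)$.

### Previous results at $p=m$

For $m=2$, Toro [T1] and Müller–Šverák [MS] obtained bi-Lipschitz parametrizations from $A\in L^2$. Bi and Zhou [BZ] proved the critical Allard theorem for $m=2$, using conformal coordinates.

For $m\ge3$, Menne's work [Me] implies that the varifold is chord-arc with small constant; see the introduction of [BZ]. This gives bi-Hölder parametrizations in $W^{1,s}$ for large finite $s$ [Re, Se1, BZ]. The known bi-Lipschitz criteria require more. Toro [T2] and David–Toro [DT] need a uniform bound on $\sum_k\beta(x,2^{-k})^2$. Martino–Rivière [MR] treat Lipschitz immersions with $m$ even and $A$ small in $W^{m/2-1,2}$, and metrics with curvature small in the Lorentz space $L^{m/2,1}$.

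### New results

**Theorem 1.** *There is an absolute constant $r_*>0$ such that, for every $\varepsilon>0$ and integer $\theta_0\ge1$, the following holds for some $\delta=\delta(m,N,\theta_0,\varepsilon)>0$. Let $V$ be an integral $m$-varifold in $B_1$ with weight $\mu$, support $\Sigma\ni0$, multiplicity at least $\theta_0$ almost everywhere, and generalized mean curvature $H$. Suppose*
$$\mu(B_1)\le(\theta_0+\delta)\omega_m,\qquad \|H\|_{L^m(\mu)}\le\delta .$$
*Then there is a $(1+\varepsilon)$-bi-Lipschitz map $f\in W^{2,m}(D_{r_*},\mathbb R^N)$ with*
$$f(0)=0,\qquad \Sigma\cap B_{r_*/2}\subset f(D_{r_*})\subset\Sigma,\qquad \|D^2f\|_{L^m}\le\varepsilon .$$
*The multiplicity equals $\theta_0$ almost everywhere on the image.*

In particular, the whole second fundamental form is small in $L^m$.

The support need not be a Lipschitz graph. Rotate each point $(x,0)\in\mathbb R^{m+1}$, $|x|<1$, in the $(x_1,x_{m+1})$-plane by a small multiple of $(1-\log|x|)^a$, where $0<a<1-1/m$. The resulting surface satisfies the hypotheses, but every direction lies in one of its tangent planes at $0$. For $m\ge3$ one can take $a=1/2$, and then $\sum_k\beta(0,2^{-k})^2=\infty$.

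We therefore need a Reifenberg theorem that involves no sum over scales.

**Theorem 2.** *Let $1\le q<\infty$, and let $0\in\Sigma\subset\mathbb R^N$ with $\Sigma\cap\overline B_1$ compact. Suppose that*
$$\sum_{z\in Z}\beta(z,r)^q\le\varepsilon^q$$
*for every $r\in(0,1]$ and every $r$-separated set $Z\subset\Sigma\cap B_1$. If $\varepsilon\le\varepsilon_0(m,N,q)$, there is a $(1+C\varepsilon)$-bi-Lipschitz map $f:D_{1/100}\to\Sigma$ with $f(0)=0$, whose image is open in $\Sigma$ and contains $\Sigma\cap B_{1/200}$. Here $C=C(m,N,q)$.*

Semmes [Se1] asked whether the chord-arc condition with small constant already gives a bi-Lipschitz parametrization; see also [T2, DT]. For a hypersurface $M\subset\mathbb R^{m+1}$ with unit normal $\nu$, and $x\in M$, define
$$\gamma_M(x,r)=\min_{|v|=1}\max\Big\{\beta(x,r,v^\perp),\ \Big|\frac{\mathcal H^m(M\cap B(x,r))}{\omega_mr^m}-1\Big|,\ \frac1{r^m}\int_{M\cap B(x,r)}|\nu-v|\Big\},$$
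and $\gamma(M)=\sup_{x,r}\gamma_M(x,r)$. If $\gamma(M)$ is small, so is Semmes's chord-arc constant, and in particular $\|\nu\|_{BMO}$.

**Theorem 3.** *Let $m\ge2$ and $\varepsilon>0$.*

*(a) For every $K\ge1$ there is a smooth embedded hypersurface $M\cong\mathbb R^m$, equal to $\mathbb R^m$ outside $B_3$, such that $\gamma(M)<\varepsilon$ and $M\cap B_3$ has no $K$-bi-Lipschitz embedding in $\mathbb R^m$.*

*(b) There is a hypersurface $M\ni0$, homeomorphic to $\mathbb R^m$, smooth away from $0$ and flat outside a compact set, such that $\gamma(M)<\varepsilon$, $\lim_{r\to0}\sup_x\gamma_M(x,r)=0$, and no neighbourhood of $0$ in $M$ has a bi-Lipschitz embedding in $\mathbb R^m$.*

Well-behaved spaces without bi-Lipschitz parametrizations were found by Semmes [Se2], Laakso [La] and Bishop [Bi]. To my knowledge the small-constant question had remained open. Theorem 3 shows that Theorem 1 cannot be deduced from the previously known chord-arc property.

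**Corollary 4.** *(a) Let $V$ be an integral $m$-varifold in a Riemannian manifold, with $H\in L^m_{loc}$. An open dense subset of its support is a manifold with local bi-Lipschitz $W^{2,m}$ parametrizations. This subset contains every point of density one.*

*(b) The graph of a real-valued $W^{2,m}_{loc}$ function on an open subset of $\mathbb R^m$ is locally $(1+\varepsilon)$-bi-Lipschitz to a disc, for every $\varepsilon>0$.*

Part (b) extends Toro's theorem on $W^{2,2}$ graphs [T1] to all dimensions.

## 2. Proof of Theorem 2

We build orthonormal frames at every scale and show that they are uniformly close to gradients. The analytic input is a circulation estimate in the spirit of Bourgain–Brezis–Mironescu [BBM]. Its proof uses a discrete form of the surgery on curves of Hernandez–Spector [HS].

Let $r_k=4^{-k}/10$, and let $\mathcal Q_k$ be the partition of $\mathbb R^N$ into grid cubes of side $r_k$. Constants in this section depend on $m,N,q$.

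**Lemma 2.1.** *Let $\alpha_k$, $k\ge0$, be smooth 1-forms on $\mathbb R^N$, with $|\alpha_k|\le1$ and $\alpha_0$ constant. Suppose that for $k\ge1$*
$$|\nabla\alpha_k|\le\varepsilon/r_k,\qquad \sum_{Q\in\mathcal Q_k}\sup_Q|\alpha_k-\alpha_{k-1}|^q\le\varepsilon^q .$$
*Then there is a function $u$ with $u(0)=0$ such that, for all $k\ge0$,*
$$|u(y)-u(x)-\alpha_k(x)(y-x)|\le C\varepsilon r_k\qquad\text{if }|x-y|\le2r_k.$$

*Proof.* Write $|\Gamma|$ for length. Call a polygonal path *regular* if its length in every ball of radius $\rho$, counted with multiplicity, is at most $C_0\rho$. Here $C_0=C_0(N)$ is large.

*Step 1: regular paths.* Let $\Gamma$ be regular and $L=\max(|\Gamma|,r_j)$. For $k>j$, the path meets at most $CL/r_k$ cubes of $\mathcal Q_k$ and has length at most $Cr_k$ in each. By Hölder's inequality, for $n\ge j$,
$$\int_\Gamma|\alpha_n-\alpha_j|\le C\varepsilon\sum_{k>j}r_k(L/r_k)^{1-1/q}\le C\varepsilon L.\tag{2.1}$$
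Suppose $\Gamma$ is also closed, and let $j$ be the least index with $r_j\le|\Gamma|$. For $1\le i\le j$ we have $|\Gamma|\le4r_i$, so the gradient bound gives $|\oint_\Gamma\alpha_i|\le4\varepsilon|\Gamma|$. Also $\oint_\Gamma\alpha_0=0$. Together with (2.1) this gives
$$\Big|\oint_\Gamma\alpha_n\Big|\le C\varepsilon|\Gamma|\qquad\text{for all }n.\tag{2.2}$$

*Step 2: all loops.* Let $\Gamma=(v_0,\dots,v_l=v_0)$ be a closed walk along edges of a lattice $h\mathbb Z^N$. Choose $a<b$ with $|v_a-v_b|_{\ell^1}\le h(b-a)/2$ and with $b-a$ minimal. Let $\sigma$ be a shortest lattice path from $v_a$ to $v_b$.

By minimality, $|v_i-v_j|_{\ell^1}>h(j-i)/2$ for $a\le i<j<b$. Hence the loop formed by $(v_a,\dots,v_b)$ and the reverse of $\sigma$ is regular. Its length is at most $\frac32h(b-a)$. Replacing $(v_a,\dots,v_b)$ by $\sigma$ shortens $\Gamma$ by at least $\frac12h(b-a)$.

By induction on length, $\Gamma$ is a sum of regular loops of total length at most $3|\Gamma|$. So (2.2) holds for lattice loops. Every closed polygon $\Gamma$ is a uniform limit of lattice loops of length at most $C|\Gamma|$. Thus $|\oint_\Gamma\alpha_n|\le\Lambda|\Gamma|$ for all closed polygons, with $\Lambda=C\varepsilon$.

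*Step 3: the potential.* Define
$$u_n(x)=\inf_\Gamma\Big(\int_\Gamma\alpha_n+\Lambda|\Gamma|\Big),$$
over polygonal paths from $0$ to $x$. By Step 2, $u_n$ is finite and $u_n(0)=0$. Appending a segment shows that
$$\Big|u_n(y)-u_n(x)-\int_{[x,y]}\alpha_n\Big|\le\Lambda|x-y|.$$
Segments are regular. By (2.1) and the gradient bound, $u_n$ satisfies the desired estimate for $k\le n$. The $u_n$ are uniformly Lipschitz, and any subsequential limit is the required $u$. ∎

**Planes.** Let $S=\Sigma\cap\overline B_{1/20}$. Let $Z_k$ be a maximal $r_k$-separated subset of $S$, with $Z_0=\{0\}$. For $z\in Z_k$ let $P_{k,z}$ attain $\beta_{k,z}=\beta(z,10r_k)$. Since $Z_k$ splits into boundedly many $10r_k$-separated sets, $\sum_z\beta_{k,z}^q\le C\varepsilon^q$.

For $k\ge1$ and $x\in\mathbb R^N$, consider the pairs $(j,z)$ with $j\in\{k-1,k\}$, $z\in Z_j$ and $|x-z|<3r_j$. Let $b_k(x)$ be the largest corresponding $\beta_{j,z}$, or $0$ if there is none. The corresponding planes all approximate $\Sigma$, from both sides, in a common ball of radius $r_k$ centred on $\Sigma$. They therefore differ by at most $Cb_k(x)$. Also $\sum_{Q\in\mathcal Q_k}\sup_Qb_k^q\le C\varepsilon^q$.

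Choose nonnegative $\psi_{k,z}\in C_c^\infty(B(z,3r_k))$ with $|\nabla\psi_{k,z}|\le C/r_k$, whose sum $\psi_k$ is at most $1$ and equals $1$ on the $r_k$-neighbourhood of $S$. Let $\Pi$ be the nearest-point retraction onto the Grassmannian. Put $P_0\equiv P_{0,0}$ and
$$P_k=\Pi\Big(\sum_{z\in Z_k}\psi_{k,z}P_{k,z}+(1-\psi_k)P_{k-1}\Big).$$
Near $\operatorname{spt}\psi_k$ we have $\psi_{k-1}=1$, so there $P_k$ and $P_{k-1}$ involve only the planes just compared. Elsewhere $P_k=P_{k-1}$. Hence $P_k$ is well defined and smooth, and
$$|P_k-P_{k-1}|\le Cb_k,\qquad|\nabla P_k|\le C\varepsilon/r_k,$$
$$\beta(x,2r_k,P_k(x))\le C\varepsilon\qquad(x\in S).\tag{2.3}$$

**Frames.** For nearby planes $P,P'$, let $R(P,P')$ be the orthogonal polar factor of $P'P+(I-P')(I-P)$. It depends smoothly on $(P,P')$, maps $P$ onto $P'$, and satisfies $R(P,P)=I$.

Let $E_0$ be a constant $N\times m$ matrix whose columns are an orthonormal basis of $P_0$, and set $E_k=R(P_{k-1},P_k)E_{k-1}$. Then $E_k$ is an orthonormal frame of $P_k$, and $|E_k-E_{k-1}|\le Cb_k$. Since $R$ is orthogonal,
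$$|\nabla E_k|\le|\nabla E_{k-1}|+C\varepsilon/r_k,$$
and so $|\nabla E_k|\le C\varepsilon/r_k$. Lemma 2.1, applied to each column, gives $u:\mathbb R^N\to\mathbb R^m$ with $u(0)=0$ and
$$|u(y)-u(x)-E_k(x)^T(y-x)|\le C\varepsilon r_k\qquad(|x-y|\le2r_k).\tag{2.4}$$

**Conclusion.** For distinct $x,y\in S$, take $k$ with $r_{k+1}<|x-y|\le r_k$. Then (2.3) and (2.4) show that $u|_S$ is $(1+C\varepsilon)$-bi-Lipschitz.

Suppose $w\in D_{1/100}$ and $d=\operatorname{dist}(w,u(S))=|w-u(x)|>0$, with $x\in S$. Then $d<1/100$ and $|x|<3/100$. Take $k$ with $r_{k+1}<d\le r_k$. By (2.3), some $y\in\Sigma$ is within $C\varepsilon d$ of $x+E_k(x)(w-u(x))$. This $y$ lies in $S$, and (2.4) gives $|u(y)-w|\le C\varepsilon d<d$, a contradiction.

Thus $D_{1/100}\subset u(S)$, and $f=(u|_S)^{-1}$ on $D_{1/100}$ proves Theorem 2. ∎

## 3. Theorem 1: the bi-Lipschitz parametrization

Divide $V$ by $\theta_0$, so that its multiplicities lie in $\{1,1+1/\theta_0,\dots\}$. Write $T$ for its tangent plane. In this section $o(1)$ tends to $0$ with $\delta$, uniformly in $V$, the point and the radius. We use four standard facts.

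**(V1)** For small $\delta$, $\mu(B(x,r))\ge cr^m$ whenever $x\in\Sigma$ and $B(x,r)\subset B_1$ [Al, 8.3].

**(V2)** A sequence of such varifolds with locally bounded mass and $\|H\|_{L^m}\to0$ subconverges to a stationary varifold with multiplicities in the same set [Si, 42.7–42.8]. By (V1), the supports converge locally in Hausdorff distance.

**(V3)** Let such a stationary varifold contain $0$ in its support. If its mass in $B_R$ is at most $\omega_mR^m$, it is a multiplicity-one disc there, by the monotonicity formula. There is also $\tau_0>0$ such that, if its mass in $B_R$ is at most $(1+\tau_0)\omega_mR^m$ for all large $R$, it is a multiplicity-one plane. This follows from Allard's theorem as $R\to\infty$ and the constancy theorem, taking $\tau_0<1/\theta_0$.

**(V4)** If $L$ is an affine plane parallel to $P$, then [Si, 22.2]
$$\int_{B(x,3r/4)}|T-P|^2d\mu\le C\int_{B(x,r)}\big(r^{-2}\operatorname{dist}(y,L)^2+r^2|H|^2\big)d\mu(y).$$

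The next lemma is the chord-arc property credited to Menne above.

**Lemma 3.1.** *For $x\in\Sigma\cap B_{1/2}$ and $r\le1/8$ there is a plane $P$ with*
$$\beta(x,r,P)+\Big|\frac{\mu(B(x,r))}{\omega_mr^m}-1\Big|+r^{-m}\int_{B(x,r)}|T-P|^2d\mu=o(1).$$

*Proof.* Take a sequence $V_i$ with $\delta_i\to0$. By (V2) and (V3), it subconverges to a multiplicity-one disc.

Fix $0<\tau<\tau_0$. Suppose that for infinitely many $i$ the mass ratio is at least $1+\tau$ at some $x_i\in\Sigma_i\cap B_{1/2}$ and some radius at most $1/4$. Let $\rho_i$ be the supremum of these radii at $x_i$. Convergence to the disc forces $\rho_i\to0$.

Rescale $B(x_i,\rho_i)$ to $B_1$. A limit has mass ratio at most $1+\tau$ in every $B_R$ with $R>1$, and mass at least $(1+\tau)\omega_m$ in $\overline B_1$. This contradicts (V3).

So all these mass ratios are at most $1+o(1)$. By (V2) and (V3), any sequence of rescaled balls $B(x_i,2r_i)$ with $r_i\le1/8$ subconverges to a multiplicity-one disc, both as varifolds and in support. The lemma follows. ∎

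In particular, for small $\delta$, $\mu$ equals $\mathcal H^m$ restricted to $\Sigma$ in $B_{1/2}$. Define
$$e(x,r)=\min_{L\text{ affine}}\Big(r^{-m-2}\int_{B(x,r)}\operatorname{dist}(y,L)^2d\mu\Big)^{1/2},\qquad h(x,r)=\|H\|_{L^m(B(x,r),\mu)}.$$

**Lemma 3.2.** *There are $\lambda\in(0,1/8)$ and $C_1$ such that, for small $\delta$, $x\in\Sigma\cap B_{1/4}$ and $r\le1/8$,*
$$e(x,\lambda r)\le\tfrac12e(x,r)+C_1h(x,r).$$

*Proof.* We use the De Giorgi–Allard blow-up, with Lemma 3.1 in place of monotonicity. The constants $C$ below do not depend on $\lambda$.

Suppose the claim fails for a given $\lambda$. After rescaling to $x=0$, $r=1$, we get a sequence with $\delta_i\to0$ and
$$e_i(0,\lambda)>\tfrac12e_i+i\,h_i,\qquad e_i=e_i(0,1),\quad h_i=h_i(0,1).$$
Since $e_i(0,\lambda)\le\lambda^{-(m+2)/2}e_i$, we have $e_i>0$ and $h_i/e_i\to0$.

Rotate so that the optimal plane is $P+c_i$, with $P=\mathbb R^m$ and $c_i\perp P$. By Lemma 3.1, $e_i\to0$, $c_i\to0$, and $\Sigma_i\cap B_1$ converges to the unit disc of $P$. By (V4), $\int_{B_{3/4}}|T-P|^2d\mu_i\le Ce_i^2$.

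For a small fixed $\eta>0$, consider the compact set
$$G_i=\Big\{y\in\Sigma_i\cap\overline B_{1/2}:\ \int_{B(y,\rho)}|T-P|^2d\mu_i\le\eta\rho^m\text{ for all }\rho\le\tfrac14\Big\}.$$
The Vitali covering lemma gives $\mu_i(\overline B_{1/2}\setminus G_i)\le Ce_i^2$. Comparing $P$ with the planes of Lemma 3.1 gives, for large $i$,
$$\beta(y,\rho,P)\le1/100\qquad(y\in G_i,\ \rho\le1/4).\tag{3.1}$$
So $G_i$ lies in the graph of $c_i+w_i$, where $w_i:P\to P^\perp$ is $1$-Lipschitz and $\sup|w_i|\to0$.

Let $F_i$ be the projection of $G_i$ to $P$. For $\xi\in D_{1/4}\setminus F_i$, the distance $d=\operatorname{dist}(\xi,F_i)$ is at most $1/8$ when $i$ is large. Apply (3.1) at scale $2d$ above a nearest point of $F_i$. This gives a ball of radius $d/4$, centred on $\Sigma_i$ and contained in $B_{1/2}$, that projects into $D(\xi,d/2)$. The ball misses $G_i$ and has measure at least $cd^m$. A Vitali covering by the discs $D(\xi,d/2)$ now gives $|D_{1/4}\setminus F_i|\le Ce_i^2$.

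Since $|Dw_i|\le C|T-P|$ a.e. on $F_i$, it follows that $\|w_i\|_{W^{1,2}(D_{1/4})}\le Ce_i$. Test the first variation with $\zeta(Py)$, where $\zeta\in C_c^\infty(D_{1/4},P^\perp)$, cut off vertically away from $\Sigma_i$. The area formula and the bounds on the two exceptional sets give
$$\Big|\int Dw_i\cdot D\zeta\Big|\le C_\zeta(e_i^2+h_i).$$
Thus $w_i/e_i$ subconverges in $L^2(D_{1/4})$ to a harmonic $w$ with $\|w\|_{L^2}\le C$.

Let $\ell$ be the affine Taylor polynomial of $w$ at $0$, and use the graph of $c_i+e_i\ell$ as a competitor in $e_i(0,\lambda)$. The complement of $G_i$ contributes $o(e_i^2)$, because its measure is $O(e_i^2)$ and the heights tend to $0$. Therefore
$$\limsup_i\frac{e_i(0,\lambda)^2}{e_i^2}\le C\lambda^{-m-2}\int_{D_\lambda}|w-\ell|^2\le C\lambda^2.$$
This is a contradiction for small $\lambda$. ∎

**Summing at one scale.** Choose $p\ge m$ with $\lambda^{-m/p}\le3/2$, and set
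$$I(r)=\Big(r^{-m}\int_{B_{1/4}}e(x,r)^pd\mu(x)\Big)^{1/p}.$$
By Fubini's theorem and the upper mass bound,
$$r^{-m}\int_{B_{1/4}}h(x,r)^pd\mu\le\delta^{p-m}r^{-m}\int_{B_{3/8}}|H(y)|^m\mu(B(y,r))\,d\mu(y)\le C\delta^p.$$
Lemma 3.2 gives $I(\lambda r)\le\frac34I(r)+C\delta$. Since $I=o(1)$ on $[\lambda/8,1/8]$, we conclude that
$$\sup_{r\le1/8}I(r)=o(1).\tag{3.2}$$

Next let $z\in\Sigma\cap B_{1/8}$, $r\le1/100$ and $x\in\Sigma\cap B(z,r/2)$. We claim that
$$\beta(z,r)\le Ce(x,8r)^{2/(m+2)}.\tag{3.3}$$
By (V1), $\Sigma\cap B(z,6r)$ lies within $s=Cr\,e(x,8r)^{2/(m+2)}$ of a plane $L$, which we may take through $z$.

Conversely, let $w\in L\cap B(z,r)$, and write $d=\operatorname{dist}(w,\Sigma)=|w-y|<r$ with $y\in\Sigma$. Suppose $d>C's$, with $C'$ large. The disc given by Lemma 3.1 at $(y,2d)$ lies within $s+o(1)d$ of $L$, so it is nearly parallel to $L$. Then $w$ is within $d/4$ of this disc, and hence within $d/2$ of $\Sigma$. This contradiction proves (3.3).

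Put $q=p(m+2)/2$ and average the $q$-th power of (3.3) over $x\in B(z,r/2)$. For every $r$-separated $Z\subset\Sigma\cap B_{1/8}$, (3.2) gives
$$\sum_{z\in Z}\beta(z,r)^q\le CI(8r)^p=o(1).$$
Theorem 2, applied to $100\Sigma$, gives a $(1+o(1))$-bi-Lipschitz map $f:D_\rho\to\Sigma$, $\rho=10^{-4}$, with $f(0)=0$. Its image is relatively open and contains $\Sigma\cap B_{\rho/2}$.

With $g=Df^TDf$, the first variation formula becomes the weak equation
$$\partial_i\big(\sqrt{\det g}\,g^{ij}\partial_jf\big)=\sqrt{\det g}\;H\circ f.\tag{3.4}$$
To justify it, take a test function $\zeta$ and extend $\zeta\circ f^{-1}$ to a Lipschitz field, compactly supported in an open set that meets $\Sigma$ exactly in the image of $f$. Test with its mollifications $X_j$, and use that $X_j\circ f\to\zeta$ weak-$*$ in $W^{1,\infty}$.

## 4. Theorem 1: second derivatives

After a dilation, Theorem 1 follows from (3.4) and the next proposition. In this section $o(1)$ tends to $0$ with $\kappa$.

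**Proposition 4.1.** *Let $f:D_{20}\to\mathbb R^N$ be $(1+\kappa)$-bi-Lipschitz, with $\kappa$ small. Suppose $\partial_i(\sqrt{\det g}\,g^{ij}\partial_jf)=h$ and $\|h\|_{L^m}\le\kappa$. Then there is a $(1+o(1))$-bi-Lipschitz map $\Psi:D_{1/30}\to D_{20}$ with $\Psi(0)=0$, $f\circ\Psi\in W^{2,m}$ and $\|D^2(f\circ\Psi)\|_{L^m}=o(1)$.*

By invariance of domain, the image of $\Psi$ contains $D_{1/40}$. This gives the covering assertion of Theorem 1.

*Proof.* Write $[F]_{s,D}=(|D|^{-1}\int_D|F|^s)^{1/s}$. Let $Q(x)$ be the projection onto the normal space of $f$ at $x$. We use that $|Q'-Q|$ is comparable to $|Q'Df|$ for every projection $Q'$ of the same rank.

**Step 1: small oscillation.** For every disc $D\subset D_{20}$ there is a linear isometry $L:\mathbb R^m\to\mathbb R^N$ with
$$[Df-L]_{s,D}=o(1)\quad\text{for each fixed }s<\infty.\tag{4.1}$$
Indeed, as $\kappa\to0$ the rescaled maps subconverge to an affine isometry. Their gradients converge weakly, and then strongly in $L^2$ because $|Df|^2\le m(1+\kappa)^2$. Boundedness gives the other exponents.

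Let $\varphi_r$ be a radial mollifier supported in $D_r$, and put $f_r=\varphi_r*f$. By (4.1), $Df_r$ is pointwise $o(1)$-close to an isometry, and $r|D^2f_r|=o(1)$. Let $g_r$, $Q_r$ and $H_r=g_r^{ij}Q_r\partial_{ij}f_r$ be the metric, normal projection and mean curvature of $f_r$. Put
$$t(x,r)=\min_{Q_0}[Q-Q_0]_{2,D(x,r)},\qquad \bar h(x)=[h]_{2,D(x,2r)},$$
where $Q_0$ ranges over projections of rank $N-m$. By (4.1), $t=o(1)$.

**Step 2: comparison with $f_r$.** If $D(x,2r)\subset D_{20}$, then
$$|H_r(x)|\le o(1)\frac{t(x,2r)}r+C\bar h(x),\tag{4.2}$$
$$\frac{t(x,r)}r\le C[\nabla Q_r]_{2,D(x,r)}+o(1)\frac{t(x,2r)}r+C\bar h(x).\tag{4.3}$$

To prove these, let $Q_0$ attain $t=t(x,2r)$, and put $w=Q_0f$, $w_r=Q_0f_r$. Then $[Dw]_{2,D(x,2r)}\le Ct$. Hence $|Q_r-Q_0|+r|D^2w_r|\le Ct$ on $D(x,r)$.

Let $\tilde w$ be harmonic in $D(x,2r)$ with the boundary values of $w$. The coefficients of the equation are $C\kappa$-close to $\delta^{ij}$, so the energy estimate gives
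$$[Dw-D\tilde w]_{2,D(x,2r)}\le C(\kappa t+r\bar h(x)).$$
Since $\varphi_r*\tilde w=\tilde w$ on $D(x,r)$, the same bound holds for $r|\Delta w_r(x)|$ and for $[Dw-Dw_r]_{2,D(x,r)}$. Now (4.2) follows from
$$H_r=\Delta w_r+(g_r^{ij}-\delta^{ij})\partial_{ij}w_r+g_r^{ij}(Q_r-Q_0)\partial_{ij}f_r.$$
Also
$$|Q-Q_r|\le C|Q_r(Df-Df_r)|\le C|Dw-Dw_r|+C|Q_r-Q_0|\,|Df-Df_r|.$$
Thus $[Q-Q_r]_{2,D(x,r)}\le o(1)t+Cr\bar h(x)$. Poincaré's inequality for $Q_r$ gives (4.3).

**Step 3: an elliptic estimate.** If $D(y,6\rho)\subset D_{20}$ and $r\le\rho$, then
$$\|\nabla Q_r\|_{L^m(D(y,\rho))}\le C\|H_r\|_{L^m(D(y,2\rho))}+o(1).\tag{4.4}$$

Let $A$ be an injective $N\times m$ matrix, with columns $A_j$, metric $g_A$ and normal projection $Q_A$. For functions $S$ with values in symmetric $N\times N$ matrices, define
$$\mathcal D_AS=\Big((\partial_iS)A_j-(\partial_jS)A_i,\ \ g_A^{ij}(\partial_iS)A_j,\ \ \partial_iS-Q_A\partial_iS-(\partial_iS)Q_A\Big).$$
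Differentiating $Q_r\partial_jf_r=0$ and $Q_r^2=Q_r$ gives $\mathcal D_{Df_r}Q_r=(0,-H_r,0)$.

The symbol of $\mathcal D_A$ is injective. Indeed, suppose it annihilates $S$ at $\xi\ne0$. The first component gives $SA_j=\xi_jv$ for some vector $v$, and the second gives $v=0$. Hence $S=SQ_A=Q_AS$, and the third component gives $S=0$.

For a constant isometry $L$ and $S\in C_c^\infty$, the gradient $\nabla S$ is therefore obtained from $\mathcal D_LS$ by a smooth multiplier homogeneous of degree zero, with bounds uniform in $L$. The standard Calderón–Zygmund estimates [St] give, for every disc $D$,
$$\inf_c[\nabla S-c]_{1,D}\le C\sum_{j\ge1}2^{-j}[\mathcal D_LS]_{5/4,\,2^jD}.\tag{4.5}$$

We now freeze coefficients, as in the theory of equations with VMO coefficients [Kr]. Let $U=D(y,2\rho)$ and $S\in C_c^\infty(U)$. For every disc $D'$ there is an isometry $L$ with $[\mathbf 1_U(Df_r-L)]_{8,D'}=o(1)$. If $D'$ meets $U$ and has radius at most $\rho$, apply (4.1) to $D'$ enlarged by $r$. Otherwise apply it to $D(y,3\rho)$.

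Use the $L$ belonging to $D'=2^JD$ in (4.5), together with
$$|\mathcal D_LS|\le|\mathcal D_{Df_r}S|+C|Df_r-L||\nabla S|.$$
Apply Hölder's inequality for $j\le J$, and the bound $|Df_r-L|\le C$ for $j>J$. With $\mathcal M_s$ the $L^s$ maximal function and $\#$ the sharp maximal function, we get
$$(\nabla S)^\#\le C\mathcal M_{5/4}(\mathcal D_{Df_r}S)+\big(C2^{-J}+C_J\,o(1)\big)\mathcal M_{3/2}(\nabla S).$$
Choose $J$ large and then $\kappa$ small. Since $m>3/2$, the Fefferman–Stein and maximal inequalities [St] give $\|\nabla S\|_{L^m}\le C\|\mathcal D_{Df_r}S\|_{L^m}$.

Take $S=\chi(Q_r-Q_L)$, where $\chi$ cuts off between $D(y,\rho)$ and $U$, and $L$ satisfies (4.1) on $D(y,3\rho)$. The cutoff error is at most $C[Q_r-Q_L]_{m,U}=o(1)$. This proves (4.4).

**Step 4: $Q\in W^{1,m}$.** First,
$$t(x,2r)\le C[t(\cdot,r)]_{2,D(x,3r)}.\tag{4.6}$$
Indeed, $t(x,2r)^2$ is comparable to the mean of $|Q(y)-Q(z)|^2$ over pairs in $D(x,2r)$. Dividing $[y,z]$ into eight equal parts reduces to pairs at distance less than $r/2$. These are controlled by the right side.

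Fix $r<1$. Call $D(y,\rho)$ admissible if $\rho\ge r$ and $D(y,20\rho)\subset D_{20}$. Let $X<\infty$ be the supremum of $r^{-1}\|t(\cdot,r)\|_{L^m(D(y,\rho))}$ over admissible discs.

Discs with $\rho\le3r$ contribute $o(1)$. For $\rho>3r$, apply in turn (4.3), (4.4) with radius $2\rho$, (4.2) and (4.6). Taking $L^2$ averages at a fixed radius is bounded on $L^m$, since $m\ge2$. We obtain
$$r^{-1}\|t(\cdot,r)\|_{L^m(D(y,\rho))}\le o(1)+o(1)\,r^{-1}\|t(\cdot,r)\|_{L^m(D(y,5\rho))}.$$
The disc $D(y,5\rho)$ is covered by boundedly many admissible discs of radius $\rho/2$. Hence $X\le o(1)+o(1)X$, so $X=o(1)$ uniformly in $r$. Since $|\nabla(\varphi_r*Q)|\le Ct(\cdot,r)/r$, letting $r\to0$ gives
$$\|\nabla Q\|_{L^m(D_1)}=o(1).$$

**Step 5: a Sobolev frame.** We construct an orthonormal tangent frame $E$ on $D_{1/2}$ with $\|\nabla E\|_{L^m}=o(1)$. Such frames go back to Uhlenbeck and Hélein [He]; here is a direct argument.

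For $0<s\le1/4$ let $T_s=\Pi(I-\varphi_s*Q)$. Let $G$ be the maximal function of $\mathbf 1_{D_1}|\nabla Q|$. Then
$$|\nabla T_s|+|\partial_sT_s|\le C[\nabla Q]_{1,D(x,s)}\le C\min(G,1/s).$$
Since $|\nabla T_{1/4}|=o(1)$, the plane field $T_{1/4}$ has an orthonormal frame $E_{1/4}$ with gradient $o(1)$.

Solve $\partial_sE_s=[\partial_sT_s,T_s]E_s$. Then $E_s$ is an orthonormal frame of $T_s$, and $\partial_sE_s=(\partial_sT_s)E_s$ is normal to $T_s$. The normal part of $\partial_iE_s$ is $(\partial_iT_s)E_s$. For the tangential part,
$$|\partial_s(E_s^T\partial_iE_s)|=|\partial_sE_s^T\,\partial_iE_s-\partial_iE_s^T\,\partial_sE_s|\le C\min(G,1/s)^2.$$
As $\int_0^\infty\min(G,1/s)^2ds=2G$, we get $|\nabla E_s|\le CG+o(1)$. A subsequential limit as $s\to0$ is the required frame.

**Step 6: reparametrization.** We use the following theorem of Bourgain and Brezis [BB, Theorem 5].

> Every closed 2-form $\Omega\in L^m(\mathbb R^m)$ equals $dY$ for a 1-form $Y$ with $\|Y\|_{L^\infty}+\|\nabla Y\|_{L^m}\le C\|\Omega\|_{L^m}$.

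Let $\alpha=E^Tdf$, an $\mathbb R^m$-valued 1-form. Then $df=E\alpha$ and $d\alpha=dE^T\wedge df$. Let $\bar E$ be the mean of $E$, and let $\chi$ cut off between $D_{1/4}$ and $D_{1/2}$. The form $d(\chi(E-\bar E)^Tdf)$ has $L^m$ norm $o(1)$ and equals $d\alpha$ on $D_{1/4}$. By the quoted theorem, on $D_{1/4}$ we can write
$$\alpha=du+Y,\qquad u(0)=0,\qquad\|Y\|_{L^\infty}=o(1).$$

The matrix $E^TDf$ has Gram matrix $g=I+o(1)$. By (4.1) and Poincaré's inequality for $E$, it has mean oscillation $o(1)$ on every disc. So on each disc $D\subset D_{1/4}$ there is an orthogonal matrix $O$ with $[Du-O]_{2m,D}=o(1)$.

Morrey's inequality on the disc with diameter $[x,y]$ now shows that $u$ is $(1+o(1))$-bi-Lipschitz on $D_{1/8}$. By invariance of domain, $u(D_{1/8})\supset D_{1/10}$. Replace $f$ and $E$ by $f\circ u^{-1}$ and $E\circ u^{-1}$. In these coordinates $|\alpha-dx|=o(1)$ on $D_{1/10}$.

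Put $\tilde\alpha=dx+\tilde\chi(\alpha-dx)$, where $\tilde\chi$ cuts off between $D_{1/20}$ and $D_{1/10}$. Then
$$\|\tilde\alpha-dx\|_{L^\infty}+\|d\tilde\alpha\|_{L^m}=o(1).$$
Give $m\times m$ matrix functions $Z$ on $\mathbb R^m$ the norm $\|Z\|=\|Z\|_{L^\infty}+\|\nabla Z\|_{L^m}$. The operators
$$\mathcal A_0Z=d(Z\,dx),\qquad\mathcal AZ=d(Z\tilde\alpha)=dZ\wedge\tilde\alpha+Z\,d\tilde\alpha$$
take values in closed $L^m$ forms, and $\|\mathcal A-\mathcal A_0\|=o(1)$.

Use the Bourgain–Brezis theorem to solve $\mathcal A_0Z_0=d\tilde\alpha$ and $\mathcal A_0Z_{j+1}=(\mathcal A_0-\mathcal A)Z_j$. The sum $Z=\sum Z_j$ satisfies $\mathcal AZ=d\tilde\alpha$ and $\|Z\|=o(1)$. Hence $(I-Z)\tilde\alpha=dv$, with $v(0)=0$ and $\|Dv-I\|_{L^\infty}=o(1)$. So $v$ is a $(1+o(1))$-bi-Lipschitz homeomorphism of $\mathbb R^m$.

On $D_{1/20}$ we have $df=E(I-Z)^{-1}dv$. Therefore, on $D_{1/30}$,
$$D(f\circ v^{-1})=\big(E(I-Z)^{-1}\big)\circ v^{-1}.$$
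The gradient of the right side has $L^m$ norm $o(1)$. The map $\Psi=u^{-1}\circ v^{-1}$ proves the proposition, and with it Theorem 1. ∎

**Proof of Corollary 4.** (a) Embed the manifold isometrically in some $\mathbb R^N$. This changes $H$ by a locally bounded term. In any open set meeting the support, let $\theta_0$ be the essential infimum of the multiplicity. Some point of that set has density $\theta_0$. Since $\|H\|_{L^m}$ is scale invariant, Theorem 1 applies in small balls about this point. It also applies, with $\theta_0=1$, at any point of density one.

(b) Let $w$ be the continuous representative of the function. After translating and dilating its graph $\Sigma$, we may assume that $w(0)=0$ and that $\|D^2w\|_{L^m}\le\delta$ on a large fixed disc.

Let $Q\subset\mathbb R^m$ be a grid cube of side $r\le1$ meeting $D_1$, and put $h_Q=\|D^2w\|_{L^m(9Q)}$. There is an affine $\ell$ with $|w-\ell|\le Ch_Qr$ on $9Q$. Put $W=(1+|\nabla\ell|^2)^{1/2}$. Over $9Q$, the graph lies in a slab of width $Ch_Qr/W$ and separates its two faces. So $\beta(z,r)\le Ch_Q/W$ for $z\in\Sigma$ above $Q$.

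An $r$-separated subset of $\Sigma$ has at most $CW$ points above $Q$. Thus $\sum_z\beta(z,r)^m\le C\sum_Qh_Q^m\le C\delta^m$, and Theorem 2 applies. ∎

## 5. Proof of Theorem 3

The obstruction adapts Bishop's carpet argument [Bi]. Holes of relative size $a$ remove a fraction about $a^m$ of the area, but in $\mathbb R^m$ a curve can avoid them at a cost in length of about $a^{m+1}$. We perforate the surface until the remaining set has very small area, and then stretch that set using Kuiper's corrugations [Ku]. Small area keeps the chord-arc constant from accumulating when this is repeated.

**Lemma 5.1.** *There is $c_0=c_0(m)>0$ with the following property. For $k=1,\dots,n$, let $Y_k\subset\mathbb R^m$ be finite and $t_k$-separated, let $0<b_k\le1/100$, and put $\tau_k=t_kb_k^{-m-1}$. Suppose*
$$\sum_kb_k^{m+1}\le c_0,\qquad\tau_1\le\ell/100,\qquad\tau_{k+1}\le b_kt_k/10.\tag{5.1}$$
*Then every disc of radius $\ell$ contains a curve of length at most $2\ell$, with endpoints at least $\ell/2$ apart, that misses $D(y,b_kt_k)$ for all $k$ and all $y\in Y_k$.*

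*Proof.* Scale so that $\ell=1$. Let $\Gamma_0$ be a unit segment whose midpoint is the centre of the disc. Given $\Gamma_{k-1}$ of length at most $2$, we construct $\Gamma_k$. We drop the index $k$ from $Y,t,b,\tau$.

Cut $\Gamma_{k-1}$ into at most $3/\tau$ arcs of length at most $\tau$, and replace the arcs by their chords. Translate this polygon by a vector $w\in D_\tau$. An *incidence* is a pair consisting of a translated edge and a point of $Y$ at distance less than $2bt$ from it.

A disc of radius $\tau$ contains at most $C(\tau/t)^m$ points of $Y$. By Fubini's theorem, the mean number of incidences over $w\in D_\tau$ is at most
$$Ct^{-m}\sum_{\text{edges }I}(|I|+bt)(bt)^{m-1}\le Cb^{m-1}/t.$$
Choose $w$ with at most this many incidences, and such that the polygon misses $Y$. The latter holds for almost every $w$, since $m\ge2$.

The discs $D(y,t/3)$ are disjoint. Consider an incidence whose edge has both ends outside $D(y,t/3)$. The edge crosses this disc in a chord of length at least $t/2$. Replace the chord by two segments, moving its midpoint perpendicularly by $6bt$. The new segments stay in the closed disc, miss $D(y,2bt)$, and add at most $Cb^2t$ to the length. The total cost is at most $Cb^{m+1}$.

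At most two incidences per edge remain. For these, project the portion inside $D(y,2bt)$ radially onto $\partial D(y,2bt)$. The total cost is at most $Ct/\tau=Cb^{m+1}$.

The resulting curve $\Gamma_k$ misses every $D(y,2b_kt_k)$ with $y\in Y_k$, and $|\Gamma_k|\le|\Gamma_{k-1}|+Cb_k^{m+1}$. So the lengths stay below $2$ if $c_0$ is small. The curve $\Gamma_k$ lies within $3\tau_k$ of $\Gamma_{k-1}$, and its endpoints move by at most $3\tau_k$. By (5.1),
$$\sum_{j>k}3\tau_j\le b_kt_k/3,\qquad\sum_j3\tau_j\le1/30.$$
Hence $\Gamma_n$ has the required properties. ∎

**Lemma 5.2.** *For $0<\varepsilon\le1$ there is $\sigma=\sigma(m,\varepsilon)>0$ with the following property. Let $M\cong\mathbb R^m$ be a smooth embedded hypersurface, equal to a hyperplane outside a compact set, with $\gamma(M)<\varepsilon$. Then there is $\eta=\eta(M)>0$ such that, for every compact $X\subset M$ with $\mathcal H^m(X)<\eta$, every neighbourhood $U$ of $X$ in $M$ and every $d>0$, some smooth embedding $\Phi:M\to\mathbb R^{m+1}$ satisfies*
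$$\Phi=\mathrm{id}\text{ off }U,\qquad|\Phi-\mathrm{id}|\le d,\qquad\gamma(\Phi(M))<\varepsilon,$$
$$|D\Phi(x)\xi|\ge(1+\sigma^2/4)|\xi|\qquad(x\in X,\ \xi\in T_xM).$$

*Proof.* We may decrease $d$, and shrink $U$ so that it is open and bounded with $\mathcal H^m(U)<2\eta$. Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on $X$.

Let $\Phi_0$ be the inclusion. For $i=1,\dots,m+1$, let $\psi$ be the $i$-th coordinate function on $M$. Let $\nu$ be the unit normal of the immersion $\Phi_{i-1}$, and let $\nabla\psi\in\mathbb R^{m+1}$ be the tangential gradient along that immersion. Define
$$\Phi_i=\Phi_{i-1}+\frac{\sqrt2\,\sigma\chi}{\lambda}\sin(\lambda\psi)\,\nu-\frac{\sigma^2\chi^2}{4\lambda}\sin(2\lambda\psi)\,\nabla\psi.$$
Then
$$D\Phi_i=D\Phi_{i-1}+\Big(\sqrt2\,\sigma\chi\cos(\lambda\psi)\,\nu-\tfrac12\sigma^2\chi^2\cos(2\lambda\psi)\,\nabla\psi\Big)\otimes d\psi+O(1/\lambda).$$
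Since $2\cos^2s-\cos2s=1$, the induced metrics satisfy
$$g_i\ge g_{i-1}+\sigma^2\chi^2d\psi^2-O(1/\lambda)\,g_0.$$
Choose $\lambda$ very large at each step, and put $\Phi=\Phi_{m+1}$. Because $\sum_idx_i^2=g_0$ on $M$, the stretching inequality holds on $X$. Also $|\Phi-\mathrm{id}|\le d$ and $|D\Phi-D\Phi_0|\le C(m)\sigma$.

Choose $\rho=\rho(M)$ so that, in the cylinder of radius and height $5\rho$ about each $x\in M$, the surface $M$ is a graph over $T_xM$ with slope at most $\sigma$. Let $\sigma$ be small and $d\le\rho/10$. Then $\Phi$ is injective on each such graph, and hence is an embedding. In each ball of radius $2\rho$ centred on it, $\Phi(M)$ is a graph of slope at most $C\sigma$. This gives $\gamma_{\Phi(M)}(\cdot,r)\le C\sigma\le\varepsilon/2$ for $r\le\rho$, once $\sigma=\sigma(m,\varepsilon)$ is fixed small enough.

For $r\ge\rho$, the preimage of $B(\Phi(x),r)$ lies between $M\cap B(x,r-2d)$ and $M\cap B(x,r+2d)$. Area elements and normals change only on $U$, and by bounded amounts. Using the vector $v$ belonging to $(x,r+2d)$, we get
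$$\gamma_{\Phi(M)}(\Phi(x),r)\le\gamma(M)+C(d/\rho+\eta/\rho^m).$$
The right side is less than $\varepsilon$ if $\eta$ and $d$ are small in terms of $M$. ∎

**Proof of Theorem 3(a).** Assume $\varepsilon\le1$. Put $\ell=1/(2K)$, and choose $J$ with $(1+\sigma^2/4)^J>8K^2$. Let $a_k=ak^{-1/m}$ and $b_k=4K^2a_k$, with $a>0$ so small that $b_k\le1/100$ and $\sum b_k^{m+1}\le c_0$. Note that $\sum a_k^m=\infty$.

We modify an embedding $F:\mathbb R^m\to\mathbb R^{m+1}$ and a compact set $X\subset\overline D_1$. Initially $F$ is the inclusion and $X=\overline D_1$. There are two operations.

*The $k$-th perforation.* Choose $s_k$ so small that $t_k=s_k/(2K)$ satisfies (5.1), and that the current surface meets each ambient cube of side $s_k$ in a subset of a $1$-Lipschitz graph.

Split the grid cubes of side $s_k$ into $2^{m+1}$ parity classes, and take the class carrying the most measure of $F(X)$. In each cube of this class that meets $F(X)$, cover that part of $F(X)$ by $Ca_k^{-m}$ open balls of radius $a_ks_k$ centred on it. Select the ball carrying the most measure of that part.

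The selected centres are $s_k$-separated. Let $Z_k\subset\overline D_1$ be their preimages, and remove the preimages of the selected balls from $X$. This multiplies $\mathcal H^m(F(X))$ by at most $1-ca_k^m$, and leaves $F$ unchanged.

*Stretching.* Since $\sum a_k^m=\infty$, finitely many further perforations make $\mathcal H^m(F(X))$ smaller than the number $\eta$ of the current surface. Apply Lemma 5.2 to $F(X)$ with $U=F(D_2)$, and replace $F$ by $\Phi\circ F$. Choose $d$ so that $Jd\le1/(16K^2)$, and $Jd\le a_ks_k/4$ for every perforation made so far.

Stop after $J$ stretchings. The final surface $M=F(\mathbb R^m)$ has $\gamma(M)<\varepsilon$ and equals $\mathbb R^m$ outside $B_3$. The final $F$ and $X$ have these properties:

1. $|F(x)-x|\le1/(16K^2)$ everywhere.
2. $|DF(x)\xi|\ge(1+\sigma^2/4)^J|\xi|$ for $x\in X$.
3. $F(Z_k)$ is $s_k/2$-separated.
4. $F(\overline D_1\setminus X)\subset\bigcup_k\bigcup_{z\in Z_k}B(F(z),2a_ks_k)$.

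Suppose $u:F(\overline D_1)\to\mathbb R^m$ is $K$-bi-Lipschitz. By property 1 and invariance of domain, its image contains the disc of radius $\ell$ about $u(F(0))$. By properties 3 and 4, the sets $Y_k=u(F(Z_k))$ are $t_k$-separated, and the discs $D(y,b_kt_k)$, $y\in Y_k$, cover $u(F(\overline D_1\setminus X))$.

Let $\Gamma$ be the curve given by Lemma 5.1. Then $\Gamma'=(u\circ F)^{-1}(\Gamma)$ is a rectifiable curve in $X$. The curve $F(\Gamma')$ has length at most $2K\ell=1$, so property 2 gives
$$|\Gamma'|<1/(8K^2).$$
On the other hand, the endpoints of $F(\Gamma')$ are at least $\ell/(2K)=1/(4K^2)$ apart. By property 1, the endpoints of $\Gamma'$ are at least $1/(8K^2)$ apart. This is a contradiction. ∎

**Proof of Theorem 3(b).** Let $\varepsilon_j=2^{-j}\varepsilon'$, with $\varepsilon'$ small. Let $M_j$ be given by (a), with $\gamma(M_j)<\varepsilon_j$ and $K=j$. Translate and dilate $M_j$ so that $B_3$ becomes $B^j=B(4^{-j}e_1,\varepsilon_j4^{-j})$. Form $M$ from $\mathbb R^m$ by replacing $\mathbb R^m\cap B^j$ with $M_j\cap B^j$ for every $j\ge1$.

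Then $M$ is homeomorphic to $\mathbb R^m$ and smooth away from $0$. Every neighbourhood of $0$ contains all but finitely many of the pieces, so it has no bi-Lipschitz embedding in $\mathbb R^m$.

Let $x\in M$. If $B(x,2r)$ meets at most one ball $B^j$, then $\gamma_M(x,r)$ is $0$ or equals $\gamma_{M_j}(x,r)<\varepsilon_j$. If it meets several, let $j$ be the least index. Then $r\ge c4^{-j}$, so the balls it meets have total radius at most $C\varepsilon_jr$. The parts of $M$ in them have total area at most $C(\varepsilon_jr)^m$. Comparison with $\mathbb R^m$ gives $\gamma_M(x,r)\le C\varepsilon_j$.

Hence $\gamma(M)<\varepsilon$ for small $\varepsilon'$. Each $M_j$ is smooth and $\varepsilon_j\to0$, so the same two cases show that $\sup_x\gamma_M(x,r)\to0$ as $r\to0$. ∎
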